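\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\bw}{{\,\bowtie}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\non}{\mathrm{non}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title[Point realizations of measure-preserving groups]{Point realizations of groups of measure-preserving transformations}
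\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism of a standard probability space is determined only almost everywhere. We ask whether representatives can be selected so as to form a group of permutations, that is, whether the point realization theorem of von Neumann and Mackey holds for arbitrary discrete groups.

We prove that this is independent of ZFC. Every group of automorphisms of cardinal $\aleph_1$ lifts to a group of Borel bijections, so the whole automorphism group does under the continuum hypothesis. On the other hand, if the whole group lifts, even by arbitrary permutations, then some subset of the square has null vertical sections and conull horizontal sections. Hence there is no lift in the random real model.

We also prove, in ZFC, that the group of interval exchanges with flips lifts. This answers a question of Cornulier.
\end{abstract}

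\maketitle

\section{Introduction}

\subsection{Context}
In ergodic theory, two transformations that agree almost everywhere are identified. A group of such classes need not come with an action on points, since each relation in the group has its own exceptional null set. For countable groups this is harmless: each automorphism of the measure algebra is induced by a point map (von Neumann \cite{vN}), and countably many null sets can be discarded. Mackey \cite{Ma} extended this to continuous actions of second countable locally compact groups.

Later work concerns Polish groups, and asks for an action which is Borel as a function of both variables. Such an action exists for closed subgroups of the infinite symmetric group (Glasner--Weiss \cite{GW}), and more generally for Polish groups of isometries of locally compact separable metric spaces (Kwiatkowska--Solecki \cite{KS}). It does not exist for the orthogonal group of a Gaussian space, and hence not for the group of all automorphisms (Glasner--Tsirelson--Weiss \cite{GTW}). This obstruction relies on the topology of the group. It does not say whether the underlying abstract group can act on points.

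Cornulier \cite{Cre} met the abstract problem in dimension 1. He proved that the group $\IET^\bw$ of interval exchanges with flips, whose elements are defined outside finite sets, cannot be made into a group of permutations of the circle by changing each element at finitely many points. He asked whether changes on null sets are enough \cite[\S 1.6]{Cre}. We answer this question, and then address it for all groups of measure-preserving transformations. As far as we know, neither a positive nor a negative answer to the general problem was known to be consistent.

\subsection{Set-up}
Let $(X,\mu)$ be a standard Borel space with a non-atomic probability measure, for instance the circle $\bfS=\R/\Z$ with Lebesgue measure. Let $\widehat{G}$ be the group of measure-preserving permutations $f$ of $X$ such that $f$ and $f^{-1}$ are $\mu$-measurable. Let $G=\Aut(X,\mu)$ be its quotient by the subgroup of permutations with null support. The cardinal of $G$ is $\cont=2^{\aleph_0}$.

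\begin{defn}
A subgroup $\Gamma$ of $G$ is {\bf realizable} if the projection $\widehat{G}\to G$ has a homomorphic section over $\Gamma$. It is {\bf Borel realizable} if there is such a section whose values are Borel bijections.
\end{defn}

Nothing is required about the dependence on the group element. Thus $G$ is realizable if and only if every measure-preserving action of every abstract group on the measure algebra of $(X,\mu)$ is induced by an action on~$X$. Our main result is the following.

\begin{thm}\label{t_main}
If ZFC is consistent, then each of the assertions ``$\Aut(X,\mu)$ is realizable'' and ``$\Aut(X,\mu)$ is Borel realizable'' is independent of ZFC.
\end{thm}

It is the combination of Corollaries \ref{c_random} and \ref{c_ch} below.

\subsection{Non-realizability results}
Consider the following form of Fubini's theorem for sets that need not be measurable:

\medskip
\noindent (SF)\quad {\it No subset of $[0,1]^2$ has all its vertical sections null and all its horizontal sections conull.}
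\medskip

It fails under the continuum hypothesis (Sierpi\'nski \cite{Si}) and it is consistent with ZFC (Friedman \cite{Fri}). It is closely related to Freiling's axioms of symmetry \cite{Fre}.

\begin{thm}\label{t_non}
If {\rm (SF)} holds, then $\Aut(X,\mu)$ is not realizable.
\end{thm}

Let $\non(\cN)$ be the least cardinal of a non-null set, let $\cov(\cN)$ be the least number of null sets covering $X$, and let $\add(\cN)$ be the least number of null sets with non-null union.

\begin{cor}\label{c_random}
If $\non(\cN)<\cov(\cN)$, then $\Aut(X,\mu)$ is not realizable. This applies to the model obtained by adding $\aleph_2$ random reals to a model of the continuum hypothesis.
\end{cor}

The same proof gives a result in ZFC. For the group $\Aut(X,\mu)$, it extends the conclusion of \cite{GTW} beyond Borel actions. Here $G$ carries its usual Polish topology, the weak topology.

\begin{thm}\label{t_univ}
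There is no realization of $G$ for which the action map $G\times X\to X$ is universally measurable.
\end{thm}

\subsection{Realizability results}
The following three results are theorems of ZFC.

\begin{thm}\label{t_borel}
Every subgroup of $\Aut(X,\mu)$ of cardinal at most $\aleph_1$ is Borel realizable.
\end{thm}

\begin{cor}\label{c_ch}
Under the continuum hypothesis, $\Aut(X,\mu)$ is Borel realizable.
\end{cor}

The bound $\aleph_1$ is optimal, since $\cont=\aleph_2$ in the model of Corollary \ref{c_random}. For non-Borel realizations there is a much easier argument, which goes further.

\begin{prop}\label{p_add}
Every subgroup of $\Aut(X,\mu)$ of cardinal at most $\add(\cN)$ is realizable. In particular, Martin's axiom implies that $\Aut(X,\mu)$ is realizable.
\end{prop}

So the realizability of $\Aut(X,\mu)$ puts no bound on the continuum. Finally, no set-theoretic hypothesis is needed for Cornulier's question, although the group involved has cardinal $\cont$.

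\begin{thm}\label{t_iet}
The group $\IET^\bw$ is Borel realizable.
\end{thm}

\begin{rem}
Theorem \ref{t_main} has a classical counterpart in which transformations are replaced with sets. The quotient map from the Borel sets to the measure algebra splits under the continuum hypothesis (von Neumann--Stone \cite{NS}), and consistently does not split (Shelah \cite{Sh}). There is one notable difference. If Lebesgue measurable representatives are allowed, then the Boolean algebra lifts in ZFC, by von Neumann's lifting theorem. For the group, the independence persists.
\end{rem}

\subsection{Outline}
In \S\ref{s_prel} we observe that extra points can always be hidden in a null set, and we recall universal Borel actions. The positive results are proved in \S\ref{s_real}. For Theorem \ref{t_borel}, a null set carries a universal action, which absorbs the errors made at each step of a transfinite induction. The difficulty is to keep it universal at limit stages, and we handle it as in the construction of an Aronszajn tree.

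The negative results are proved in \S\ref{s_non}. As in \cite{Cre}, the first step is a rigidity property of lifts of translations. There it comes from one-endedness, and here from (SF). The relation between such principles and almost translation-invariant sets of reals was studied by Laczkovich \cite{La}. The second step has to differ from that of \cite{Cre}, in view of Theorem \ref{t_iet}. It uses two compact groups acting on a Cantor space, for which no common Lebesgue density theorem holds.

\subsection{Open questions}
We do not obtain a necessary and sufficient set-theoretic condition for realizability.

\begin{que}
Does the failure of (SF) imply that $\Aut(X,\mu)$ is realizable? Is it realizable in the Cohen model?
\end{que}

\begin{que}
Is the Borel realizability of $\Aut(X,\mu)$ consistent with $\cont>\aleph_1$?
\end{que}

\begin{que}
Does ZFC prove that the orthogonal group of a separable Hilbert space, acting on the associated Gaussian space, is realizable?
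\end{que}

\section{Preliminaries on almost everywhere defined actions}\label{s_prel}

\noindent{\bf Convention.} For $g\in G$, we write $g(x)$ for the value at $x$ of a Borel bijection representing $g$. We write $g\cdot y$ for a genuine action of a subgroup of $G$ on a set.

\subsection{Basic facts}
We use the following facts from \cite[\S 15 and Theorem 17.41]{Ke}. An injective Borel map between standard Borel spaces is an isomorphism onto a Borel subset. Any two uncountable standard Borel spaces are isomorphic. Any two standard Borel spaces with non-atomic probability measures are isomorphic by a measure-preserving Borel bijection. In particular, we are free to choose a model for $(X,\mu)$. Every element of $G$ is represented by a Borel bijection.

Let $\Gamma$ be a subgroup of $G$, and choose Borel representatives of its elements, the unit being represented by the identity. Let $X_\Gamma$ be the set of $x\in X$ such that
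\begin{equation}\label{e_coh}
g_1(g_2(\cdots g_n(x)\cdots))=(g_1g_2\cdots g_n)(x)\quad\text{for all $n$ and all }g_1,\dots,g_n\in\Gamma.
\end{equation}
The representatives preserve $X_\Gamma$ and define an action of $\Gamma$ on it. The complement of $X_\Gamma$ is a union of at most $\max(|\Gamma|,\aleph_0)$ null Borel sets. If $\Gamma$ is countable and $B$ is a conull Borel set, then
\begin{equation}\label{e_count}
\{x\in X_\Gamma: g(x)\in B\text{ for all }g\in\Gamma\}
\end{equation}
is a conull Borel subset of $B$ on which the representatives define an action.

\subsection{Hiding extra points}
We adapt a term from \cite{Cre}.

\begin{defn}
A {\bf completion} of a subgroup $\Gamma$ of $G$ is a $\Gamma$-set $Y$ including $X$, such that for every $g\in\Gamma$ we have $g\cdot x=g(x)$ for almost every $x\in X$.
\end{defn}

A realization is a completion with $Y=X$. When only finite modifications are allowed, having a completion is much weaker than being realizable. Here the two properties are equivalent.

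\begin{lem}\label{l_hide}
If $\Gamma$ has a completion $Y$, then it is realizable. If moreover $Y$ is a standard Borel space including $X$ as a Borel subspace, and $\Gamma$ acts on $Y$ by Borel bijections, then $\Gamma$ is Borel realizable.
\end{lem}
\begin{proof}
For the first assertion, replacing $Y$ with $\Gamma\cdot X$, we can assume that $|Y|=\cont$. Choose an uncountable null Borel subset $N$ of $X$. Choose a bijection $\beta:Y\to X$ which is the identity on $X\sm N$ and maps $N\cup(Y\sm X)$ onto $N$. For $g\in\Gamma$, put $\hat g(x)=\beta(g\cdot\beta^{-1}(x))$. This defines an action on $X$. For almost every $x$ we have $x\notin N$ and $g\cdot x=g(x)\notin N$, and hence $\hat g(x)=g(x)$. A permutation agreeing almost everywhere with a measure-preserving Borel bijection belongs to $\widehat G$. Under the additional assumptions, we keep $Y$ and choose $\beta$ to be Borel.
\end{proof}

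\subsection{Universal Borel actions}
Let $\Delta$ be a countable group. A {\bf Borel $\Delta$-space} is a standard Borel space with an action of $\Delta$ by Borel bijections. It is {\bf universal} if every Borel $\Delta$-space has an equivariant Borel injection into it. The next lemma is standard, see \cite{DJK}.

\begin{lem}\label{l_univ}\
\begin{enumerate}
\item\label{u1} If $S$ is a nonempty countable set with a free action of $\Delta$, then $[0,1]^S$ is a universal Borel $\Delta$-space.
\item\label{u2} If $Z$ is a universal Borel $\Delta$-space and $\Delta'$ is a countable group including $\Delta$, then the action of $\Delta$ extends to an action of $\Delta'$ on $Z$ by Borel bijections.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{u1}) Fix $s_0\in S$. Given a Borel $\Delta$-space $Z$, choose a Borel injection $j:Z\to[0,1]$. Map $z\in Z$ to the function equal to $j(\delta^{-1}z)$ at $\delta s_0$, for $\delta\in\Delta$, and to $0$ outside $\Delta s_0$. This map is Borel, injective and equivariant.

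(\ref{u2}) By (\ref{u1}), each of the $\Delta$-spaces $Z$ and $[0,1]^{\Delta'}$ embeds into the other. The Schr\"oder--Bernstein construction, applied to equivariant Borel injections, produces an equivariant Borel bijection. We use it to transport the action of $\Delta'$ to $Z$.
\end{proof}

\section{Realizability}\label{s_real}

\subsection{Interval exchanges with flips}
That the piecewise isometries act on a larger space including the circle was observed in \cite{Cpi}. We use a concrete Borel version of this.

\begin{proof}[Proof of Theorem \ref{t_iet}]
Let $\bfS^\pm=\bfS\times\{\pm1\}$ be the set of one-sided germs $x^-,x^+$ of points of the circle, with the product Borel structure. As in \cite[\S 3.2]{Cre}, the group $\IET^\bw$ acts on $\bfS^\pm$ by taking one-sided limits, and each element acts by a Borel bijection. Hence it acts by Borel bijections on the standard Borel space $Y$ of two-element subsets of $\bfS^\pm$. Identify $x\in\bfS$ with $\{x^-,x^+\}\in Y$. If $g$ is an isometry near $x$, whether or not it preserves the orientation, then $g\cdot x=g(x)$. This holds for all but finitely many $x$, so Lemma \ref{l_hide} applies.
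\end{proof}

\subsection{Groups of cardinal at most $\add(\cN)$}

\begin{proof}[Proof of Proposition \ref{p_add}]
Put $\kappa=\add(\cN)$, and let $|\Gamma|\le\kappa$. Choose a nondecreasing family of subgroups $(\Gamma_\alpha)_{\alpha\le\kappa}$, continuous at limit ordinals, with $\Gamma_0=\{1\}$, $\Gamma_\kappa=\Gamma$, and $|\Gamma_\alpha|<\kappa$ for $\alpha<\kappa$. Fix representatives for $\Gamma$, and put $X_\alpha=X_{\Gamma_\alpha}$, as defined by (\ref{e_coh}), and $X_{\kappa+1}=\emptyset$. The family $(X_\alpha)$ is nonincreasing and continuous, $X_0=X$, and $X_\alpha$ is conull for $\alpha<\kappa$. So $X$ is the disjoint union of the $\Gamma_\alpha$-sets $X_\alpha\sm X_{\alpha+1}$. Form the disjoint union of the induced $\Gamma$-sets
\[Y=\bigsqcup_{\alpha\le\kappa}\Gamma\times_{\Gamma_\alpha}(X_\alpha\sm X_{\alpha+1}),\]
which includes $X$. Each $g\in\Gamma$ belongs to $\Gamma_\beta$ for some $\beta<\kappa$, and then $g\cdot x=g(x)$ for all $x\in X_\beta$. Thus $Y$ is a completion, and Lemma \ref{l_hide} applies. Finally, Martin's axiom implies $\add(\cN)=\cont$, see \cite{BJ}.
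\end{proof}

Even for $|\Gamma|=\aleph_1$, this argument defines each permutation on uncountably many pieces, and gives no control on its measurability in the Borel sense. To obtain Borel maps, we define each of them everywhere at some countable stage.

\subsection{Boxes}
Let $\Gamma$ be a subgroup of $G$ with $|\Gamma|\le\aleph_1$. Write it as the union of a nondecreasing family $(\Gamma_\alpha)_{\alpha<\omega_1}$ of countable subgroups, continuous at limit ordinals, with $\Gamma_0=\{1\}$. Put $J=[0,1]^\N$.

\begin{defn}
A {\bf box} of level $\alpha$ consists of a subset $S$ of $\N$, a free action of $\Gamma_\alpha$ on $S$ with infinitely many orbits, and a map $f:\N\sm S\to[0,1]$. We view it as the closed subset
\[P=\{\omega\in J:\omega=f\text{ on }\N\sm S\},\]
on which $\Gamma_\alpha$ acts by permuting the coordinates in $S$. A finite subset of $S$ is {\bf independent} for $P$ if it meets each orbit at most once.

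A box $P'=(S',f')$ of level $\beta\ge\alpha$ {\bf refines} $P=(S,f)$ if
\begin{itemize}
\item $S'$ is a $\Gamma_\alpha$-invariant subset of $S$, on which the two actions of $\Gamma_\alpha$ agree;
\item $f'$ extends $f$, and is constant on each $\Gamma_\alpha$-orbit in $S\sm S'$.
\end{itemize}
\end{defn}

Refinement is transitive. If $P'$ refines $P$, then $P'\subset P$, and this inclusion is $\Gamma_\alpha$-equivariant.

\begin{lem}\label{l_split}
Let $P$ be a box of level $\alpha$. There are pairwise disjoint boxes $P_F$ of level $\alpha+1$, indexed by the independent sets $F$ of $P$, such that $P_F$ refines $P$ and $F$ is independent for $P_F$, and such that $P\sm\bigcup_FP_F$ is a universal Borel $\Gamma_\alpha$-space.
\end{lem}
\begin{proof}
Write $P=(S,f)$, and partition $S$ into two invariant subsets $S_0$ and $S_1$, each with infinitely many orbits. There are countably many independent sets $F$. Assign to them distinct numbers $r_F\in\mathopen]0,1]$. Put $S_F=S_1\cup\Gamma_\alpha F$, and extend $f$ by the constant value $r_F$ on $S\sm S_F$.

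Both $S_F$ and $\Gamma_{\alpha+1}\times\N$ are countable free $\Gamma_\alpha$-sets with infinitely many orbits. Since $F$ is independent, there is a $\Gamma_\alpha$-equivariant bijection between them which sends the points of $F$ to points with distinct second coordinates. Transporting the action of $\Gamma_{\alpha+1}$ to $S_F$, we obtain a box $P_F$ refining $P$, for which $F$ is independent.

Every element of $P_F$ equals $r_F$ on all but finitely many orbits of $S_0$. So the $P_F$ are pairwise disjoint, and are disjoint from $\{\omega\in P:\omega=0\text{ on }S_0\}$. The latter is a $\Gamma_\alpha$-space isomorphic to $[0,1]^{S_1}$, which is universal by Lemma \ref{l_univ}(\ref{u1}).
\end{proof}

\begin{lem}\label{l_limit}
Let $\alpha_0<\alpha_1<\cdots$ be countable ordinals with supremum $\alpha$. Let $P_n$ be a box of level $\alpha_n$, with $P_{n+1}$ refining $P_n$. Suppose that there is a strictly increasing sequence of finite sets $F_n$, with $F_n$ independent for $P_n$. Then $\bigcap_nP_n$ is a box of level $\alpha$. It refines each $P_n$, and each $F_n$ is independent for it.
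\end{lem}
\begin{proof}
Write $P_n=(S_n,f_n)$, and put $S=\bigcap_n S_n$ and $f=\bigcup_n f_n$. An element of $\Gamma_{\alpha_n}$ acts compatibly on all the $S_m$ with $m\ge n$. Hence $\Gamma_\alpha=\bigcup_n\Gamma_{\alpha_n}$ acts freely on $S$. The infinite set $\bigcup_nF_n$ is included in $S$ and meets each orbit at most once, so there are infinitely many orbits. Finally, $S_n\sm S$ is the union of the $\Gamma_{\alpha_n}$-invariant sets $S_m\sm S_{m+1}$ for $m\ge n$, and on each of them $f$ is constant on $\Gamma_{\alpha_n}$-orbits.
\end{proof}

\subsection{Proof of Borel realizability}

\begin{proof}[Proof of Theorem \ref{t_borel}]
We use the model $X=[0,1]\sqcup J$, where $\mu$ is Lebesgue measure on $[0,1]$ and $\mu(J)=0$. By induction on $\alpha<\omega_1$, we construct an action of $\Gamma_\alpha$ on $X$ by Borel bijections, and a nonempty countable family $\cP_\alpha$ of pairwise disjoint boxes of level $\alpha$, such that:
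\begin{enumerate}[(a)]
\item\label{ia} the action lifts $\Gamma_\alpha$, and extends the action of $\Gamma_\beta$ for every $\beta<\alpha$;
\item\label{ib} on each $P\in\cP_\alpha$, it is the action given by the box structure;
\item\label{ic} if $\beta<\alpha$, $P\in\cP_\beta$, and $F$ is independent for $P$, then some $P'\in\cP_\alpha$ refines $P$ and has $F$ as an independent set.
\end{enumerate}
The union of these actions is then a Borel realization of $\Gamma$. We start with $\cP_0=\{J\}$.

\smallskip
{\it From $\alpha$ to $\alpha+1$.} Let $\cP_{\alpha+1}$ consist of the boxes $P_F$ given by Lemma \ref{l_split}, for all $P\in\cP_\alpha$. Then (\ref{ic}) holds, by transitivity of refinement. On the union $X_1$ of these boxes, the box structures define an action of $\Gamma_{\alpha+1}$ extending that of $\Gamma_\alpha$.

Choose Borel representatives of the elements of $\Gamma_{\alpha+1}$, using for $\Gamma_\alpha$ the action already defined. By (\ref{e_count}), they define an action of $\Gamma_{\alpha+1}$ on a conull Borel subset $X_2$ of $[0,1]$. It also extends that of $\Gamma_\alpha$.

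The remaining set $X\sm(X_1\cup X_2)$ is Borel and $\Gamma_\alpha$-invariant. It includes $P\sm\bigcup_FP_F$ for any $P\in\cP_\alpha$, so it is universal. By Lemma \ref{l_univ}(\ref{u2}), the action of $\Gamma_\alpha$ on it extends to $\Gamma_{\alpha+1}$. The three actions together satisfy (\ref{ia}) and (\ref{ib}).

\smallskip
{\it Limit stage.} Let $\alpha$ be a limit ordinal. The action of $\Gamma_\alpha$ is the union of the previous ones. Fix once and for all an increasing sequence $(\alpha_n)$ with supremum $\alpha$. Consider a triple $(\beta,P,F)$ as in (\ref{ic}), and choose $m$ with $\alpha_m>\beta$. By (\ref{ic}) at the earlier stages, we can choose boxes $P_n\in\cP_{\alpha_n}$ for $n\ge m$, and finite sets
\[F=F_m\subsetneq F_{m+1}\subsetneq\cdots,\]
such that $P_m$ refines $P$, $P_{n+1}$ refines $P_n$, and $F_n$ is independent for $P_n$. Indeed, we first choose $P_{n+1}$ so that $F_n$ remains independent, and then add to $F_n$ a point from another orbit. By Lemma \ref{l_limit}, $\bigcap_{n\ge m}P_n$ is a box of level $\alpha$ refining $P$, for which $F$ is independent.

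Let $\cP_\alpha$ consist of one such box for each of the countably many triples. Given two of the sequences $(P_n)$, either they agree for all large $n$ and define the same box, or they differ at some $n$ and define disjoint boxes. Condition (\ref{ic}) holds by construction. Condition (\ref{ib}) holds because each new box refines members of $\cP_{\alpha_n}$ for all large $n$.
\end{proof}

\section{Non-realizability of the whole automorphism group}\label{s_non}

\subsection{Thin sets}
Call a subset of $X\times X$ {\bf thin} if it is the union of a set with null vertical sections and a set with null horizontal sections. Subsets and finite unions of thin sets are thin, and $N\times X$ is thin when $N$ is null. The principle (SF) says that $X\times X$ is not thin. By the isomorphism theorem, it implies that $Z\times Z$ is not thin whenever $Z$ is a Borel set of positive measure.

\begin{lem}\label{l_rect}
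Assume {\rm (SF)}. Let $Z$ be a Borel set of positive measure, and let $U,V$ be maps from $Z$ to some set. Suppose that $U(x)=V(y)$ for all $(x,y)\in Z\times Z$ outside a thin set. Then, for some $c$, the rectangle $U^{-1}(c)\times V^{-1}(c)$ is not thin.
\end{lem}
\begin{proof}
Otherwise, write each of these rectangles as $E_c\cup E'_c$, where $E_c$ has null vertical sections and $E'_c$ has null horizontal sections. Each vertical or horizontal line meets at most one of the rectangles. So $\bigcup_cE_c$ has null vertical sections and $\bigcup_cE'_c$ has null horizontal sections. Hence $\{(x,y):U(x)=V(y)\}$ is thin. Its complement in $Z\times Z$ is also thin, contradicting (SF).
\end{proof}

\subsection{Rigidity of compact group structures}

\begin{defn}
A {\bf chart} is a Borel subset $Z$ of $X$ of positive measure, endowed with the structure of a compact metrizable group which induces its Borel structure, and whose Haar measure is proportional to $\mu|_Z$.

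For $m\in Z$, let $\lambda_m,\rho_m\in G$ be given by $x\mapsto mx$ and $x\mapsto xm$ on $Z$, and by the identity outside $Z$. Let $H(Z)$ be the group of elements of $G$ having a representative which preserves $Z$ and restricts to an automorphism of the compact group $Z$.
\end{defn}

By the isomorphism theorem, every Borel set of positive measure underlies some chart. Note that $H(Z)$ contains every element of $G$ which is the identity on $Z$.

The next proposition turns almost everywhere identities into exact ones. Each $c_i$ behaves as the unit of $Z_i$, simultaneously for all elements of the uncountable group $H(Z_i)$.

\begin{prop}\label{p_rigid}
Let $Y$ be a completion of $G$. Assume either that {\rm (SF)} holds, or that $Y=X$ and the action map is universally measurable. Let $Z_1,\dots,Z_n$ be charts whose intersection $Z$ has positive measure, and write $\lambda^i_m$ for the left translations of $Z_i$. Then there are points $c_1,\dots,c_n\in Y$ and a non-null subset $E$ of $Z$ such that, for every $i$,
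\begin{enumerate}
\item\label{r1} $H(Z_i)$ fixes $c_i$;
\item\label{r2} $x=\lambda^i_x\cdot c_i$ for all $x\in E$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a subset of $X\times X$ negligible if it is thin, under the first assumption, and if it is $(\mu\otimes\mu)$-null, under the second. For $x,y\in Z_i$, define elements of $Y$ by
\[u_i(x)=(\lambda^i_x)^{-1}\cdot x,\qquad v_i(y)=(\rho^i_y)^{-1}\cdot y.\]

For each $x\in Z_i$ we have $\lambda^i_x\cdot y=xy$ for almost every $y\in Z_i$. For each $y\in Z_i$ we have $\rho^i_y\cdot x=xy$ for almost every $x\in Z_i$. Therefore
\[\lambda^i_x\cdot y=\rho^i_y\cdot x\]
for all $(x,y)\in Z_i\times Z_i$ outside a negligible set. Under the first assumption this is the definition of thinness. Under the second it follows from Fubini's theorem: the maps $m\mapsto\lambda^i_m$ and $m\mapsto\rho^i_m$ from the compact group to $G$ are continuous, so the two exceptional sets are measurable. Since $\lambda^i_x$ and $\rho^i_y$ commute in $G$, applying the inverse of their product gives
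\begin{equation}\label{e_uv}
u_i(x)=v_i(y)\quad\text{outside a negligible set.}
\end{equation}

Let $g\in H(Z_i)$ induce the automorphism $a$ of $Z_i$. Then $g\lambda^i_xg^{-1}=\lambda^i_{a(x)}$ for every $x\in Z_i$. Hence, for almost every $x\in Z_i$,
\[g\cdot u_i(x)=(\lambda^i_{a(x)})^{-1}\cdot(g\cdot x)=u_i(a(x)).\]
As $a$ is a measure-preserving bijection of $Z_i$, the map $a\times\mathrm{id}$ preserves negligible subsets of $Z_i\times Z_i$. So (\ref{e_uv}) gives
\begin{equation}\label{e_guv}
g\cdot u_i(x)=v_i(y)\quad\text{outside a negligible set depending on $g$.}
\end{equation}

Define $U,V:Z\to Y^n$ by $U=(u_1,\dots,u_n)$ and $V=(v_1,\dots,v_n)$. By (\ref{e_uv}), there is $c=(c_1,\dots,c_n)$ such that $R=U^{-1}(c)\times V^{-1}(c)$ is not negligible. Under the first assumption this is Lemma \ref{l_rect}. Under the second, Fubini's theorem shows that $U$ and $V$ are almost everywhere equal to the same constant.

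The set $E=U^{-1}(c)$ is not null and satisfies (\ref{r2}). Given $g\in H(Z_i)$, some point of $R$ satisfies (\ref{e_guv}), which then reads $g\cdot c_i=c_i$. This proves (\ref{r1}).
\end{proof}

\subsection{Two compact groups acting on a Cantor space}\label{s_two}
For $n\ge1$, let $K_n=(\Z/2\Z)^n$, and fix a nonzero element $e_n$ of $K_n$. Thus $K_1=\{0,e_1\}$. Let $K=\prod_{n\ge1}K_n$, with its Haar probability measure. We view each $K_n$ as a subgroup of $K$, and put $e=(e_n)_{n\ge1}$. The closed set
\[A=\{x\in K:x_n\neq0\text{ for all }n\}\]
has measure $\prod_{n\ge 1}(1-2^{-n})>0$. The open subgroups
\[W_n=\{x\in K:x_1=\dots=x_{n-1}=0,\ x_n\in\{0,e_n\}\}\]
form a decreasing sequence with $W_1=K$ and $\bigcap_nW_n=\{0\}$.

We define two groups of homeomorphisms of $K$:
\begin{itemize}
\item $L_1=K\rtimes\prod_n\GL(K_n)$, acting by coordinatewise affine maps;
\item $L_2$, the group of all permutations of $K$ which, for every $n$, permute the cosets of $W_n$.
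\end{itemize}
The second is the isometry group of the translation-invariant ultrametric whose balls around $0$ are the $W_n$. Both are compact metrizable groups, act continuously, preserve the measure, and contain the translations. Let $B_i$ be the stabilizer of $0$ in $L_i$. Both $B_1$ and $B_2$ are infinite, so their Haar measures are non-atomic.

\begin{lem}\label{l_cover}
Let $\Sigma$ be a family of Borel subsets of $K$, invariant under $B_1$ and $B_2$, and closed under finite disjoint unions. Suppose that, for some $k\in A$, it contains every Borel set disjoint from $A+k$. Then $K\sm\{0\}\in\Sigma$.
\end{lem}
\begin{proof}
The group $B_1=\prod_n\GL(K_n)$ acts linearly, preserves $A$, and is transitive on $A$. So we can assume that $k=e$. We have
\[A+e=\{x\in K:x_n\neq e_n\text{ for all }n\}.\]
For $x\neq0$, let $m(x)$ be the least $m$ with $x_m\neq0$. Partition $K\sm\{0\}$ into
\[C=\{x\neq 0:x_{m(x)}=e_{m(x)}\},\qquad C'=\{x\neq 0:x_{m(x)}\neq e_{m(x)}\}.\]
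As $C$ is disjoint from $A+e$, all its Borel subsets belong to $\Sigma$. It is therefore enough to find $\varphi\in B_2$ with $\varphi(C')\subset C$.

Put
\[D_n=\{x\in W_n:x_{n+1}\notin\{0,e_{n+1}\}\}.\]
This is a union of cosets of $W_{n+1}$, it is included in $W_n\sm W_{n+1}$, and it is invariant under translation by $e_n$. Let $\varphi$ be the involution equal to $x\mapsto x+e_n$ on $D_n$ for each $n$, and to the identity elsewhere. It fixes $0$ and preserves each $W_m$. Every other coset of $W_m$ is either included in some $D_n$ with $n<m$, or disjoint from all the $D_n$, so $\varphi$ acts on it by a translation. Thus $\varphi\in B_2$.

Let $x\in C'$ and $m=m(x)$. Since $K_1=\{0,e_1\}$, we have $m\ge2$, and $x\in D_{m-1}$. The first nonzero coordinate of $\varphi(x)=x+e_{m-1}$ is $e_{m-1}$. So $\varphi(x)\in C$.
\end{proof}

\begin{rem}
Both groups are needed. Each $L_i$ preserves an ultrametric. The family of Borel sets of density zero at $0$ for this ultrametric is $B_i$-invariant and, by the Lebesgue density theorem, satisfies the other assumptions of Lemma \ref{l_cover} for almost every $k\in A$.
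\end{rem}

\subsection{Proof of non-realizability}

\begin{proof}[Proof of Theorems \ref{t_non} and \ref{t_univ}]
We use the model
\[X=K\times[0,1]\times\Z/2\Z\]
with the product measure, and write $p:X\to K$ for the first projection. For a Borel subset $C$ of $K$, let $\sigma_C\in G$ be the transformation which adds $1$ to the last coordinate on $p^{-1}(C)$ and is the identity elsewhere. It only depends on $C$ up to null sets, and $\sigma_{C\sqcup C'}=\sigma_C\sigma_{C'}$.

We first define three charts. Let $i\in\{1,2\}$, and write $\tau_k\in L_i$ for the translation by $k\in K$. The map $(k,b)\mapsto\tau_kb$ is a homeomorphism from $K\times B_i$ onto $L_i$. It sends the product of the Haar measures to the Haar measure of $L_i$, since the latter is the only probability measure invariant under the transitive action of $K\times B_i$ by left and right translations. Choose a measure-preserving Borel bijection $\theta_i:[0,1]\to B_i$. The bijection
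\[(k,t,\varepsilon)\mapsto(\tau_k\theta_i(t),\varepsilon)\]
identifies $X$ with the compact group $L_i\times\Z/2\Z$. This is the chart $Z_i$, and in it we have $p(\ell,\varepsilon)=\ell(0)$. Finally, let $Z_3$ be any chart with underlying set $p^{-1}(A)$.

Assume by contradiction that $G$ is realizable, and that either (SF) holds or the action is universally measurable. Proposition \ref{p_rigid} provides points $c_1,c_2,c_3$ and a non-null subset $E$ of $p^{-1}(A)$. As $E$ is not null, it contains a point $x$ such that $\sigma_K\cdot x=\sigma_K(x)$. In particular,
\begin{equation}\label{e_moved}
\sigma_K\cdot x\neq x.
\end{equation}
Put $k=p(x)\in A$. For any point $y$, let $\Sigma(y)$ be the family of Borel subsets $C$ of $K$ such that $\sigma_C\cdot y=y$. It is closed under finite disjoint unions. Let us check that
\[\Sigma=\{C+k:C\in\Sigma(x)\}\]
satisfies the other assumptions of Lemma \ref{l_cover}.

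Let $C$ be a Borel set disjoint from $A$. Then $\sigma_C$ is the identity on $Z_3$. So it belongs to $H(Z_3)$, and hence fixes $c_3$. It also commutes with $\lambda^3_x$, so it fixes $x=\lambda^3_x\cdot c_3$. Thus $\Sigma$ contains every Borel set disjoint from $A+k$.

Now let $i\in\{1,2\}$, and $b\in B_i$. The inner automorphism $(\ell,\varepsilon)\mapsto(b\ell b^{-1},\varepsilon)$ belongs to $H(Z_i)$, and hence fixes $c_i$. Since $b\ell b^{-1}(0)=b(\ell(0))$, it conjugates $\sigma_C$ to $\sigma_{b(C)}$. So $\Sigma(c_i)$ is $B_i$-invariant. In the chart $Z_i$ we can write $x=(\tau_kb_0,\varepsilon)$ with $b_0\in B_i$, and then $\lambda^i_x$ conjugates $\sigma_C$ to $\sigma_{b_0(C)+k}$. From $x=\lambda^i_x\cdot c_i$ we get
\[\Sigma(x)=\{b_0(C)+k:C\in\Sigma(c_i)\}=\{C+k:C\in\Sigma(c_i)\}.\]
As $k+k=0$, this means that $\Sigma=\Sigma(c_i)$. Hence $\Sigma$ is invariant under both $B_1$ and $B_2$.

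By Lemma \ref{l_cover}, $K\sm\{k\}$ belongs to $\Sigma(x)$. But $\sigma_{K\sm\{k\}}$ and $\sigma_K$ are the same element of $G$. This contradicts (\ref{e_moved}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_random}]
It is well known that $\non(\cN)<\cov(\cN)$ implies (SF), and we recall why. Let $T\subset[0,1]^2$ have null vertical sections $T_x$. Choose a non-null set $M$ of cardinal less than $\cov(\cN)$, and a point $y$ outside $\bigcup_{x\in M}T_x$. The horizontal section of $T$ at $y$ is disjoint from $M$, so it is not conull. Thus Theorem \ref{t_non} applies. In the random real model, $\non(\cN)=\aleph_1$ and $\cov(\cN)=\cont=\aleph_2$, see \cite[Chapter 7]{BJ}.
\end{proof}

\end{document}
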